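# Null controllability of one-dimensional parabolic equations with coefficients measurable in space and time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every uniformly parabolic equation in divergence form on an interval, with coefficients that are only bounded and measurable in $(t,x)$, is null controllable from every space–time set of positive measure. We also prove backward uniqueness for these equations, and null controllability of quasilinear equations for large data in any time. For a measurable diffusion coefficient comparable to a degenerate profile $a_0(x)$, we show that null controllability holds exactly when the Fragnelli–Mugnai weight $\int_0^x y\,dy/a_0(y)$ is finite.

## 1. Introduction

All functions are real, and $\|\cdot\|$ is the norm of $L^2(0,1)$. Let
$$\mathcal Lu=(au_x+bu)_x+du_x+qu,\qquad \Lambda^{-1}\le a\le\Lambda,\quad |b|,|d|,|q|\le\Lambda, \tag{1}$$
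with coefficients measurable in $(t,x)$.

### Previous results

- **Time-dependent diffusion.** Carleman estimates give null controllability when $a$ is Lipschitz in $(t,x)$ (Fursikov–Imanuvilov [FI], Imanuvilov–Yamamoto [IY]).
- **Rough time-independent diffusion.** The case $a\in BV$ is due to Fernández-Cara–Zuazua [FZ] and Le Rousseau [LeR]. Alessandrini–Escauriaza [AE] treated bounded measurable time-independent coefficients. See [MRR] for singular coefficients and [ApE, BT] for measurable control sets.
- **Measurable space–time control sets.** The heat equation was treated in [AEWZ]. X. Zhu [Z] recently added a bounded potential $q(t,x)$, with $a=1$ and $b=d=0$.
- **Backward uniqueness.** It holds under Lipschitz or Osgood continuity in time [LM, DP]. In two space dimensions it fails even for Hölder coefficients [Mi].
- **Quasilinear diffusion.** Null controllability in a prescribed time is known for small data; see [B, KLZ] and their references.
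- **Degenerate diffusion.** For $a=x^\alpha$, null controllability holds if and only if $\alpha<2$ [CMV]. More general coefficients, $C^1$ away from a zero $x_0$ and satisfying $(x-x_0)a'\le Ka$ with $K<2$, are treated in [ACF] and by Fragnelli–Mugnai [FM].

To my knowledge, null controllability and backward uniqueness were open for $u_t=(a(t,x)u_x)_x$ with $a$ merely measurable.

### New results

**Theorem 1.** Assume (1), and let $u\in C([0,T];L^2)\cap L^2(0,T;H^1_0)$ solve $u_t=\mathcal Lu$.

**(a)** If $E\subset(0,1)$ has measure $|E|\ge\mu>0$ and $0<t\le\min(1,T)$, then
$$\|u(t)\|\le e^{C/t}\,\|u(t)\|_{L^1(E)}^{1/2}\,\|u(0)\|^{1/2},\qquad C=C(\Lambda,\mu).$$

**(b)** If $D\subset(0,T)\times(0,1)$ has positive measure, then $\|u(T)\|\le C_D\|u\|_{L^1(D)}$. For each $y_0\in L^2$ there is $f$ with $\|f\|_\infty\le C_D\|y_0\|$ such that the Dirichlet solution of
$$y_t=\mathcal Ly+f1_D,\qquad y(0)=y_0$$
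satisfies $y(T)=0$. Here $C_D$ depends only on $\Lambda,T,D$. If $D=(0,T)\times E$ and $T\le1$, one can take $C_D=e^{C(\Lambda,|E|)/T}$.

**(c)** If $u(T)=0$, then $u\equiv0$.

**Corollary 2.** Let the coefficients in (1) also depend continuously on the unknown $y$, with the same bounds. For every $T$, every $D$ as above and every $y_0\in L^2$, there are a control with $\|f\|_\infty\le C_D\|y_0\|$ and a weak solution of the quasilinear problem with $y(T)=0$.

Call $a_0:(0,\infty)\to(0,1]$ a **profile** if $a_0=1$ on $[1,\infty)$ and both $a_0$ and $p(x)=x^2/a_0(x)$ are nondecreasing. This means $0\le xa_0'\le2a_0$, so the critical value $K=2$ excluded in [ACF, FM] is allowed. Put
$$H^1_{a_0}=\Big\{\phi\in L^2(0,1)\cap H^1_{\rm loc}(0,1]:\ \int_0^1a_0\phi'^2<\infty,\ \phi(1)=0\Big\}.$$

**Theorem 3.** Let $a_0$ be a profile, and let $a(t,x)$ be measurable with $\Lambda^{-1}a_0\le a\le\Lambda a_0$. Let $T>0$, and let $\omega$ be a nonempty open interval with $\bar\omega\subset(0,1)$. The equation
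$$y_t=(ay_x)_x+f1_\omega,$$
understood variationally in $H^1_{a_0}$, is null controllable in $L^2$ at time $T$ with $L^2$ controls if and only if
$$\int_0^1\frac{x}{a_0(x)}\,dx<\infty. \tag{2}$$
In that case one can take $\|f\|_\infty\le C(a_0,\Lambda,\omega,T)\|y_0\|$.

For example, $a_0=x^2(1+\gamma^{-1}\log(1/x))^\gamma$ with $\gamma>0$ gives null controllability exactly when $\gamma>1$.

The strongly degenerate interior problem of [FM] is the direct sum of two problems of this type. Hence, if $a$ is comparable to $a_0(|x-x_0|)$, it is null controllable from an open set compactly contained in $(0,1)\setminus\{x_0\}$ if and only if (2) holds and the set meets both sides of $x_0$.

### Method

The key idea of [FM] is to combine the weight $\psi$ given by $\psi'=x/a_0$ with a Hardy–Poincaré inequality that needs no condition at the degenerate point. Their Carleman computation differentiates $a$, so it is unavailable here. We send pulses along the level curves of $t-\psi_\theta(x)$, where $\psi_\theta$ is an *arrival time*. For Theorem 3, $\psi_\theta$ agrees with $\psi$ near the degenerate point, and we use a Hardy–Poincaré inequality, as in [FM].

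A Karlin–McGregor determinant [KM] shows that some combination of these pulses oscillates on the observation set with amplitude at least $e^{-Cn}$. Sturm's principle then shows that a solution with fewer than $n$ sign changes cannot be smaller than this on that set. Finally, every solution is very close to one with few sign changes. This replaces the spectral splitting of Lebeau–Robbiano [LR].

Determinants are also used in [Z], where they are compared with the explicit determinant of sine functions. That comparison relies on the principal part being $\partial_x^2$.

### Classical tools

We use the maximum principle, solvability for smooth coefficients, and the following estimates. Their constants depend only on $\Lambda$ and the geometry. The first two hold both for $w_t=(aw_x)_x$ and for $w_t=aw_{xx}$ (Moser, Krylov–Safonov). See [Li] for (H), (B), (S) and [Ar] for (G).

- **(H)** A nonnegative solution in a rectangle satisfies $w(P)\ge c\,w(P')$ if $P'$ is earlier than $P$. The constant depends on lower bounds for the time gap and for the distances to the parabolic boundary.
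- **(B)** A bounded solution that is constant on a vertical side satisfies a Hölder estimate up to that side.
- **(S)** Solutions of $w_t=(aw_x)_x$ satisfy $|w(t,x)|\le C\rho^{-3}\int_{t-\rho^2}^t\int_{x-\rho}^{x+\rho}|w|$.
- **(G)** For bounded times, the fundamental solution of $\partial_t-\mathcal L$ on $\mathbb R$ has two-sided Gaussian bounds. The Dirichlet Green function of an interval satisfies the lower bound on compact subintervals.

## 2. Sign changes

In Sections 2 and 3, $a$ is smooth and positive, but no constant depends on its derivatives. Let $L$ be either $\partial_xa\partial_x$ or $a\partial_x^2$, and let $Q=[s,T]\times[\ell,R]$.

A *solution* is continuous on $Q$, and is smooth with $w_t=Lw$ for $t>s$, $\ell<x<R$. The *bottom* of $Q$ is the side $t=s$. We write $Z(\phi)$ for the number of sign changes of a continuous function $\phi$.

The first lemma is Sturm's principle, proved by the usual nodal-domain argument (cf. [Ma]).

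**Lemma 4.** Let $w$ be a solution.

1. Suppose that on each vertical side either $w$ is constant or $w_x=0$. If $w(T,x_*)>M$, then a path in $\{w>M\}$ joins $(T,x_*)$ to the bottom.
2. If on each vertical side $w=0$ or $w_x=0$, then $Z(w(T))\le Z(w(s))$.
3. Suppose that $w=0$ on the right side, and that $w\neq0$ along some path from $(T,x_*)$ to the bottom. Then $Z(w(T)|_{[x_*,R]})\le Z(w(s))$, with no condition on the left side.

*Proof.* Components of $\{w>M\}$ are relatively open in $Q$, hence path connected. Each meets the bottom or a side that does not carry the Neumann condition. Otherwise $e^{-t}(w-M)$ would have a positive maximum in the component at which $w_x=0$, $w_{xx}\le0$ and $w_t>0$. A component meeting a side on which $w$ is constant contains that side. This proves 1.

For 2, join alternating points on the top to the bottom by paths of constant sign. Paths of opposite signs do not meet, so their endpoints occur in the same order.

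For 3, we may assume that $w>0$ on the given path $\gamma_0$. It suffices to consider points $x_*=y_0<\dots<y_m$ with $(-1)^jw(T,y_j)>0$. Suppose that a path $\gamma_{j-1}$ of constant sign joins $(T,y_{j-1})$ to the bottom. The component of $\{(-1)^jw>0\}$ containing $(T,y_j)$ misses $\gamma_{j-1}$. It therefore misses the left side and the part of the bottom to the left of the endpoint of $\gamma_{j-1}$. It also misses the right side. So it contains a path $\gamma_j$ from $(T,y_j)$ to a point of the bottom to the right of that endpoint. By induction, $Z(w(s))\ge m$. ∎

The next lemma combines the trace formula for volumes [T] with an oscillation property of Gantmacher–Krein type [GK].

**Lemma 5.** Consider $u_t=(au_x)_x$ on $(0,1)$ with a homogeneous Dirichlet or Neumann condition at each end. Suppose that $\int a(t,\cdot)\phi'^2\ge\lambda\|\phi\|^2$ for all $t$ and all $\phi$ in a subspace $X\subset H^1$ of codimension at most $m$. Given $t_1>0$, every solution with $L^2$ data is a sum $u=w+z$ of solutions such that $w(0)$ is smooth, satisfies the boundary conditions, and
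$$Z(w(0))<2m,\qquad\|w(0)\|\le\|u(0)\|,\qquad\|z(t_1)\|\le e^{-\lambda t_1/2}\|u(0)\|.$$

*Proof.* Let $s_1\ge s_2\ge\cdots$ be the singular values of the compact operator $S:u(0)\mapsto u(t_1)$. We first show that $s_{2m}\le e^{-\lambda t_1/2}$, and may assume $s_{2m}>0$.

Let $G(t)>0$ be the Gram determinant of the solutions starting from the first $2m$ orthonormal eigenvectors of $H=S^*S$. Then
$$G'/G=-2\sum_{i=1}^{2m}\int a\,\phi_i'^2$$
for any orthonormal basis $(\phi_i)$ of their span at time $t$. We can choose $m$ of the $\phi_i$ in $X$. Hence $s_{2m}^{4m}\le G(t_1)\le e^{-2m\lambda t_1}$, as claimed.

Let $F$ be the span of the eigenvectors of $H$ with eigenvalue greater than $s_{2m}^2$. Put $k=\dim F<2m$, let $\Pi$ be the orthogonal projection onto $F$, and take $w(0)=\Pi u(0)$. The two norm bounds follow.

The operator $S^*$ is the propagator for the coefficient $a(t_1-t,x)$. So elements of $F$ are smooth and satisfy the boundary conditions, and $H$ does not increase $Z$, by Lemma 4.

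It remains to bound $Z$ on $F$ when $k\ge1$. Choose $k$ interior points at which evaluation is injective on $F$. Take nonnegative smooth bumps with disjoint supports around these points, and let $Y$ be their span. If the supports are small enough, $\Pi:Y\to F$ is bijective. Given $\phi\in F$, choose $g_j\in Y$ with $\Pi g_j=(H|_F)^{-j}\phi$. Then
$$\|H^jg_j-\phi\|\le C_\phi\,(s_{2m}/s_k)^{2j}\to0,\qquad Z(H^jg_j)\le Z(g_j)\le k-1.$$
Passing to an almost everywhere convergent subsequence gives $Z(\phi)\le k-1$. ∎

## 3. The main estimate

**Lemma 6.** Let $A$ be a $2n\times2n$ matrix with $\sum_i|A_{ij}|\le1$ for each $j$, and $\det A\ge\eta^{2n}$ with $\eta>0$. Then there are $c_i\in[-1,1]$ and indices $j_0<\dots<j_n$ such that
$$\sum_ic_iA_{ij_l}=(-1)^l\frac{\eta^2}{2n},\qquad0\le l\le n.$$

*Proof.* Let $m_k>0$ be the largest modulus of a $k\times k$ minor. Hadamard's inequality gives $m_n\le1$, so $m_{2n}/m_n\ge\eta^{2n}$. Thus $m_k\ge\eta^2m_{k-1}$ for some $k>n$. By Cramer's rule, a submatrix realizing $m_k$ has an inverse with entries of modulus at most $\eta^{-2}$. Solve the corresponding $k\times k$ system with alternating right-hand side $\pm\eta^2/(2n)$, and set the other $c_i$ to zero. ∎

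For a profile $a_0$ and $0<\theta\le1$, define
$$r(x)=\min\{x,\sqrt{\theta a_0(x)}\},\qquad \psi_\theta'=\frac r{a_0}=\min\Big\{\frac x{a_0},\sqrt{\frac\theta{a_0}}\Big\},\qquad h=\frac{r^2}{a_0}\le\theta .$$
Thus $\psi_\theta$ is the Fragnelli–Mugnai weight where $p\le\theta$. The function $r$ is nondecreasing, and $r/x\le1$ is nonincreasing, so $r$ is $1$-Lipschitz.

**Proposition 7.** Let $0<\ell<R$ and $J=\int_\ell^Rdx/r$. Assume that $T-s\ge\theta J$ and $\Lambda^{-1}a_0\le a\le\Lambda a_0$ on $Q$. Let
$$R=x_0>x_1>\dots>x_{2n}>x_*\ge\ell,\qquad\psi_\theta(x_{j-1})-\psi_\theta(x_j)\ge2\theta.$$
Let $w$ be a solution that vanishes on the right side and has $Z(w(s))<n$. If $|w|>M>0$ along a path from $(T,x_*)$ to the bottom, then
$$M\le e^{CJ}\max_{1\le j\le2n}|w(T,x_j)|,\qquad C=C(\Lambda).$$

*Proof.* Since $\psi_\theta'=h/r\le\theta/r$, we have $4n\theta\le\psi_\theta(R)-\psi_\theta(\ell)\le\theta J$. In particular $J\ge4n$.

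**Step 1: pulses in disjoint tubes.** For $1\le i\le2n$, put
$$t_i(x)=T-\psi_\theta(x_i)+\psi_\theta(x),\qquad\Omega_i=\{(t,x)\in Q:|t-t_i(x)|<\theta\}.$$
Then $t_{i+1}\ge t_i+2\theta$. So the tubes are disjoint, and at each time $\Omega_i$ lies to the right of $\Omega_j$ if $i<j$. They meet neither the bottom nor the right side.

Choose smooth functions $0\le f_i(t)\le1$, supported in $|t-t_i(\ell)|<\theta$ and equal to $1$ for $|t-t_i(\ell)|\le\theta/2$. Let $v_i$ solve the equation in $\Omega_i$, with data $f_i$ on $x=\ell$ and zero data on the curved sides. Those sides are Lipschitz graphs over the $t$-axis, so $v_i$, extended by zero, is continuous on $Q$. Also $0\le v_i\le1$. We claim that
$$v_i(T,x_i)\ge\eta:=e^{-CJ}. \tag{3}$$

For $\ell\le x\le x_i$, let $P(x)=(t_i(x),x)$ and consider the box
$$|y-x|\le r(x)/8,\qquad|t-t_i(x)|\le h(x)/2.$$
In this box $a_0$ and $\psi_\theta'$ are within a factor $2$ of their values at $x$. Thus $|t_i(y)-t_i(x)|\le h(x)/4$, and the part of the box with $y\ge\ell$, $t\le T$ lies in $\Omega_i$. Rescale space by $r(x)$ and time by $h(x)$. The equation then has ellipticity constant $2\Lambda$, and the curve $P$ has slope between $1/2$ and $2$.

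By (B), there is $\kappa=\kappa(\Lambda)\in(0,1/16)$ such that $v_i(P(x))\ge1/2$ when $x\le\ell+\kappa r(\ell)$. For larger $x$, the Lipschitz bound on $r$ gives $x-\ell\ge\kappa r(x)/2$. So (H) yields
$$v_i(P(x))\ge c(\Lambda)\,v_i\big(P(x-\kappa r(x)/4)\big).$$
Each such step contributes at least $\kappa/4$ to $\int dx/r$. Starting from $x_i$, we reach $[\ell,\ell+\kappa r(\ell)]$ in at most $4J/\kappa$ steps. This proves (3).

**Step 2: a determinant inequality.** Let $V_i$ be the solution in all of $Q$ with data $f_i$ on the left side and zero on the bottom and right side. Then $V_i\ge0$ and $\sum_iV_i\le1$. On the simplex $R\ge y_1\ge\dots\ge y_k\ge\ell$, put
$$\Delta_k(t,y)=\det[V_i(t,y_j)]_{i,j\le k},\qquad\Pi_k(t,y)=\prod_{i\le k}v_i(t,y_i),$$
with $\Delta_0=\Pi_0=1$. We show by induction that $\Delta_k\ge\Pi_k$.

Both functions vanish for $t\le t_k(\ell)-\theta$. They also vanish on the faces $y_1=R$ and $y_j=y_{j+1}$. For $t>t_k(\ell)-\theta$ we have $f_i(t)=0$ for all $i<k$. Hence, on the remaining face $y_k=\ell$,
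$$\Delta_k=f_k\Delta_{k-1}\ge f_k\Pi_{k-1}=\Pi_k.$$
Thus $\Delta_k\ge\Pi_k\ge0$ on the parabolic boundary.

The function $\Delta_k$ solves $\partial_t\Delta_k=\sum_jL_{y_j}\Delta_k$, so $\Delta_k\ge0$ by the maximum principle. A negative minimum of $e^{-t}(\Delta_k-\Pi_k)$ could therefore occur only off the parabolic boundary, at a point where $\Pi_k>0$. Near such a point $\Pi_k$ solves the same equation, so no such minimum exists. This completes the induction. By (3),
$$\det[V_i(T,x_j)]_{i,j\le2n}\ge\eta^{2n}.$$

**Step 3: counting signs.** Lemma 6 gives $V=\sum c_iV_i$ with $|V|\le1$ such that $V(T)$ takes the values $\pm\eta^2/(2n)$ alternately at $n+1$ of the points $x_j$.

The solution $w+MV$ equals $w$ on the bottom and does not vanish on the given path. By Lemma 4(3), it has fewer than $n$ sign changes on $[x_*,R]$ at time $T$. Hence $|w(T,x_j)|\ge M\eta^2/(2n)$ for some $j$. Since $2n\le J$, the proposition follows. ∎

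## 4. Proof of Theorem 1 and Corollary 2

Besides (a), we shall prove
$$\|u(t)\|\le e^{C(n+n^2\tau)}\big(\|u(t+\tau)\|+e^{-cn^2t}\|u(0)\|\big) \tag{4}$$
for $t,\tau>0$ with $t+\tau\le\min(1,T)$ and all integers $n\ge\max(t^{-1},\tau^{-1/2})$. Here $C,c>0$ depend only on $\Lambda$.

### 4.1. Reductions

Extend the coefficients, keeping (1), and mollify them. By the energy estimate and dominated convergence, the corresponding solutions converge in $C([0,T];L^2)$. So it suffices to prove (a) and (4) for smooth coefficients.

Next we remove the lower-order terms. Let $g$ and $g^*$ solve
$$g_t=\mathcal Lg,\qquad-g_t^*=(ag_x^*-dg^*)_x-bg_x^*+qg^*,$$
with $g(-1,\cdot)=1$, $g^*(2,\cdot)=1$, and $ag_x+bg=ag^*_x-dg^*=0$ at $x=0,1$. Reflect $a,q,g,g^*$ evenly and $b,d$ oddly to obtain periodic weak solutions on $\mathbb R$. Then (G) gives $C^{-1}\le g,g^*\le C$ for $0\le t\le1$.

Put
$$\varrho=gg^*,\qquad j=g^*(ag_x+bg)-g(ag_x^*-dg^*),\qquad v=u/g.$$
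Direct computation gives
$$\varrho_t=j_x,\qquad j|_{x=0,1}=0,\qquad\varrho v_t-jv_x=(a\varrho v_x)_x.$$
In particular $\int_0^1\varrho\,dx$ is constant, and we normalize it to $1$ by scaling $g^*$.

The coordinate $\xi=\int_0^x\varrho(t,y)\,dy$ satisfies $\xi_x=\varrho$ and $\xi_t=j$. In the variables $(t,\xi)$ the equation becomes
$$v_t=(a\varrho^2v_\xi)_\xi,\qquad v|_{\xi=0,1}=0.$$
At each time, norms and measures change by factors bounded in terms of $\Lambda$. We may therefore assume $b=d=q=0$ when proving (a) and (4).

Apply Lemma 5 with $X$ the space of functions having mean zero on each of $n$ equal subintervals. For given $t$ and $n$, it yields
$$u=w+z,\qquad Z(w(0))<2n,\qquad\|z(t)\|\le e^{-cn^2t}\|u(0)\|. \tag{5}$$

### 4.2. Proof of (a)

We first show that a Dirichlet solution with $Z(w(0))<n$ satisfies
$$\|w(t)\|_\infty\le e^{C(\Lambda,\mu)n}\|w(t)\|_{L^1(E)}\qquad\text{for }t\ge1/n. \tag{6}$$

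Let $|w(t)|$ attain its maximum at $x_*$. The set
$$E'=\{x\in E:|w(t,x)|\le2\mu^{-1}\|w(t)\|_{L^1(E)}\}$$
has measure at least $\mu/2$. After a reflection, we may assume $|E'\cap(x_*,1)|\ge\mu/4$. Put $\rho=\mu/(48n)$. A maximal $2\rho$-separated subset of $E'\cap(x_*,1)$ has at least $\mu/(16\rho)=3n$ points. Discard the rightmost one and keep $2n$ of the others.

Translate the interval to $[1,2]$, and take $a_0=1$ and $\theta=\rho^2$. Then $r=\psi_\theta'=\rho$, $J=1/\rho$, and $\theta J=\rho<t$. For each $0<M<\|w(t)\|_\infty$, Lemma 4(1) supplies the path required in Proposition 7. That proposition gives (6).

Now put $\sigma=\|u(t)\|_{L^1(E)}\le\|u(0)\|$. By (5) and (6), there are $C_1,C_2$ such that
$$\|u(t)\|\le e^{C_1n}\sigma+e^{-C_1n}\|u(0)\|\qquad\text{for all }n\ge n_0=\lceil C_2/t\rceil.$$
If $\sigma=0$, let $n\to\infty$. Otherwise take the least $n\ge n_0$ with $e^{2C_1n}\sigma\ge\|u(0)\|$. Then $\|u(t)\|\le2e^{C_1n}\sigma$, and either $n=n_0$ or $e^{C_1(n-1)}\le(\|u(0)\|/\sigma)^{1/2}$. In both cases (a) follows.

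### 4.3. Proof of (b)

We use the telescoping argument of [PW, AEWZ]. Let $D_t$ be the slice of $D$ at time $t$. The set $F=\{t:|D_t|\ge|D|/(2T)\}$ has positive measure. Let $t_*<T$ be a density point of $F$, and put
$$t_k=t_*+\delta(2/3)^k,\qquad\delta_k=t_k-t_{k+1}.$$
For small $\delta\le1$, we have $t_0\le T$, and $F$ fills at least half of every interval $(t_k-\delta_k/2,t_k)$.

Let $A_k=\|u(t_k)\|$, and let $\sigma_k$ be the integral of $|u|$ over $D\cap\{t_{k+1}<t<t_k\}$. For $t\in F\cap(t_k-\delta_k/2,t_k)$, use $A_k\le C\|u(t)\|$ and apply (a) with initial time $t_{k+1}$ and $E=D_t$. Squaring and integrating in $t$ gives
$$A_k^2\le e^{K/\delta_k}\sigma_kA_{k+1},$$
with $K$ independent of $k$. Since $3/\delta_k=2/\delta_{k+1}$,
$$e^{-2K/\delta_k}A_k\le\big(\sigma_k\,e^{-3K/\delta_k}A_{k+1}\big)^{1/2}\le\sigma_k+e^{-2K/\delta_{k+1}}A_{k+1}.$$
Summing gives $A_0\le e^{6K/\delta}\|u\|_{L^1(D)}$. The energy estimate then gives the bound for $\|u(T)\|$. For $D=(0,T)\times E$ with $T\le1$, take $t_*=0$ and $\delta=T$.

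The time-reversed adjoint equation again satisfies (1). Its observability inequality and the Hahn–Banach theorem give the control $f\in L^\infty(D)$ with the stated bound.

### 4.4. Proof of (4) and (c)

Let $Z(w(0))<n$, $t\ge1/n$, $\tau\ge n^{-2}$ and $w(t)\ne0$. By (6) with $\mu=1/2$, the open set
$$U=\{x:|w(t,x)|>M\},\qquad M=\tfrac12e^{-Cn}\|w(t)\|_\infty,$$
has measure greater than $1/2$.

Divide $(0,1)$ into $24n$ equal intervals. At least $8n$ of them have at least a quarter of their length in $U$. Among these choose $I_1,\dots,I_{2n}$, ordered from right to left, whose concentric open triples are disjoint and contained in $(0,1)$. Let $x_i$ be the centre of $I_i$. Choose $\phi_i\in C_c^\infty(U\cap I_i)$ with $0\le\phi_i\le1$ and $\int\phi_i\ge|I_i|/8$.

Let $V_i$ and $v_i$ be the Dirichlet solutions with value $\phi_i$ at time $t$, on $(0,1)$ and on the triple of $I_i$ respectively. Extend $v_i$ by zero. After scaling, (G) gives $v_i(t+n^{-2},x_i)\ge c$. Iterating (H) then gives
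$$v_i(t+\tau,x_i)\ge\eta:=e^{-Cn^2\tau}.$$

On the ordered simplex, $\det[V_i(\cdot,y_j)]$ and $\prod_iv_i(\cdot,y_i)$ agree at time $t$ and vanish on all faces. The comparison in Step 2 of Proposition 7 gives $\det[V_i(t+\tau,x_j)]\ge\eta^{2n}$.

Let $V=\sum c_iV_i$ be given by Lemma 6. At time $t$, the function $w+MV$ has the same sign as $w$ everywhere. So it has fewer than $n$ sign changes at time $t+\tau$, which forces $\|w(t+\tau)\|_\infty\ge M\eta^2/(2n)$. Applying (6) at time $t+\tau$ with $E=(0,1)$, we obtain
$$\|w(t)\|\le e^{C(n+n^2\tau)}\|w(t+\tau)\|.$$
Use this with $2n$ in place of $n$. Together with (5) and $\|z(t+\tau)\|\le\|z(t)\|$, it proves (4).

Now suppose that $u(T)=0$ but $u(0)\neq0$, and let $t_0>0$ be the first time at which $u$ vanishes. Shifting the time origin, we may assume $t_0\le1$. Choose $t,\tau>0$ with $t+\tau=t_0$ and $C\tau<ct$. Letting $n\to\infty$ in (4) gives $u(t)=0$, a contradiction. ∎

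### 4.5. Proof of Corollary 2

For $\zeta\in L^2((0,T)\times(0,1))$, freeze the coefficients at $y=\zeta$. Let $\Gamma(\zeta)$ be the set of trajectories of this linear equation from $y_0$ to $0$ whose controls satisfy $\|f\|_\infty\le C_D\|y_0\|$. It is convex, and it is nonempty by Theorem 1(b).

These sets are uniformly bounded in $L^2(H_0^1)\cap H^1(H^{-1})$. By the Aubin–Lions lemma, they all lie in one compact convex subset of $L^2$.

If $\zeta_k\to\zeta$ in $L^2$, the frozen coefficients converge boundedly in measure. We can therefore pass to weak limits in the equation and in the endpoint conditions, so $\Gamma$ has closed graph. The Kakutani–Fan–Glicksberg theorem gives $y\in\Gamma(y)$. ∎

## 5. Proof of Theorem 3

The class of coefficients is invariant under time reversal. By duality, it suffices to prove the following for solutions of $u_t=(au_x)_x$. If (2) holds, then
$$\|u(T)\|\le C\|u\|_{L^1((0,T)\times\omega)}. \tag{7}$$
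If (2) fails, then (7) fails even with the $L^2$ norm on the right.

### 5.1. Hardy–Poincaré inequality and approximation

For $\phi\in H^1_{a_0}$ or $\phi\in H^1$, and $0<\delta\le1$,
$$\int_0^\delta|\phi-\phi(\delta)|^2\le4\int_0^\delta x^2\phi'^2\le4p(\delta)\int_0^\delta a_0\phi'^2. \tag{8}$$
Indeed, $g=\phi-\phi(\delta)$ satisfies $\int_\epsilon^\delta g^2\le-2\int_\epsilon^\delta xgg'$. Apply Cauchy–Schwarz and let $\epsilon\to0$. By (8), functions that are constant near $0$ are dense in $H^1_{a_0}$.

For small $\nu>0$, the function $a_0^\nu(x)=a_0(\max(x,\nu))$ is a profile, and $a_0^\nu\ge a_0$. Extend $a$ by $a_0$ outside the time interval. Replace it by $a_0(\nu)$ for $x<\nu$ and by $1$ for $x>1$, and mollify at scale $\nu/4$. This gives smooth coefficients $a^\nu$, converging to $a$ almost everywhere, with
$$(2\Lambda)^{-1}a_0^\nu\le a^\nu\le2\Lambda a_0^\nu.$$

Let $u^\nu$ be the solution for $a^\nu$ with the same initial value as $u$, the Neumann condition at $0$, and the Dirichlet condition at $1$. These solutions are bounded in $L^\infty(L^2)\cap L^2(H^1_{a_0})$. Testing with functions that are constant near $0$ identifies their weak limit as $u$ and gives $u^\nu(T)\rightharpoonup u(T)$. By Aubin–Lions, $u^\nu\to u$ in $L^2((0,T)\times\omega)$.

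It therefore suffices to prove estimates for $u^\nu$ that are uniform in $\nu$. We drop the superscript on $a$ and $u$, and rename $2\Lambda$ as $\Lambda$.

### 5.2. Necessity

Suppose that (2) fails, and put
$$\Phi(x)=\int_x^1\frac{y-x}{a_0(y)}\,dy.$$
Then $a_0\Phi''=1$, $\Phi'(1)=0$, and $\Phi(0+)=\infty$.

Fix $0<\alpha<\inf\omega$ and let $\nu<\epsilon<\alpha$. Take a nonnegative $u(0)\in C_c^\infty(0,\epsilon)$ of integral $1$. Then $u\ge0$ and $\int_0^1u\le1$. The function $W=1-\int_0^xu$ satisfies
$$W_t=aW_{xx},\qquad0\le W\le1,\qquad W_x(t,1)=0,$$
and $W(0,x)=0$ for $x\ge\epsilon$. Comparison on $[\epsilon,1]$ gives
$$W(t,x)\le\frac{\Phi(x)+\Lambda t}{\Phi(\epsilon)}.$$

Hence $\int_0^1u(T)\ge1-\Lambda T/\Phi(\epsilon)$, while $\int_\alpha^1u(t)\le W(t,\alpha)\le C/\Phi(\epsilon)$. Extend $u$ by zero to $t<0$ on $x>\alpha$. By (S), $u\le C/\Phi(\epsilon)$ on $(0,T)\times\omega$.

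Let $\nu\to0$ and then $\epsilon\to0$. The observation tends to zero while $\liminf\|u(T)\|\ge1$. Thus observability fails.

### 5.3. Sufficiency: choice of scales

Assume (2). From now on, constants may depend on $a_0,\Lambda,\omega$. Put
$$N(\theta)=\int_{\{x<1:\ p(x)>\theta\}}\frac{dx}{\sqrt{\theta a_0(x)}},\qquad\theta_n=n^{-2}+\inf\{\theta>0:N(\theta)\le n\}.$$
The function $N$ is nonincreasing, and Fubini's theorem gives
$$\int_0^\infty N(\theta)\,d\theta=2\int_0^1\frac{x}{a_0(x)}\,dx<\infty.$$
By the layer-cake formula, the sum over $n\ge1$ of the infima above is at most this integral. Therefore
$$N(\theta_n)\le n,\qquad\theta_n\text{ is decreasing},\qquad\sum_n\theta_n<\infty,\qquad n\theta_n\to0. \tag{9}$$

Fix a large $n$ and write $\theta=\theta_n$. Splitting the integral according to whether $p\le\theta$ gives
$$\int_\epsilon^1\frac{dx}r\le n+\log\frac1\epsilon. \tag{10}$$
This remains true for any larger profile, such as $a_0^\nu$ or $1$. Also $p(e^{-n})\le\theta$, since otherwise $N(\theta)>\int_{e^{-n}}^1dx/x=n$. Thus $r(e^{-n})=e^{-n}$.

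Partition $(e^{-n},1)$ by the points $y_0=e^{-n}$, $y_{k+1}=y_k+r(y_k)$, merging the last incomplete cell with its predecessor. The cell starting at $y_k$ has length between $r(y_k)$ and $3r(y_k)$, and contributes at least $1/2$ to $\int dx/r$. Together with $(0,e^{-n})$, we obtain by (10) at most $5n$ cells $I$, each of length at least $e^{-n}$.

Use (8) on the first cell. On the others use Poincaré's inequality and $r(y_k)^2\le\theta a_0(y_k)$. This gives
$$\|\phi\|^2\le4\Lambda\theta\int_0^1a\,\phi'^2+e^n\sum_I\Big(\int_I\phi\Big)^2,\qquad\phi\in H^1. \tag{11}$$

### 5.4. Estimating the cell integrals

Fix $\omega'=[\bar x-\rho,\bar x+\rho]\subset\omega$.

**Lemma 8.** Let $n$ be large and $t-s=51n\theta$. Let $w$ be a smooth solution on $[s,t]\times[0,1]$ with the boundary conditions of §5.1 and $Z(w(s))<10n$. Put $\sigma=\sup_{[s,t]\times\omega'}|w|$. Then, for every interval $I\subset(0,1)$,
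$$\Big|\int_Iw(t)\Big|\le e^{Cn}\sigma+4e^{-3n}\|w(s)\|.$$

*Proof.* By (9), we may assume $t-s\le1$. Put
$$W(t',x)=\int_0^xw(t',y)\,dy-\int_0^{\bar x}w(s,y)\,dy.$$
Then $W$ solves $W_t=aW_{xx}$, is constant on $x=0$, and has $W_x=0$ on $x=1$. By the mean value theorem, $Z(W(s))\le Z(w(s))+1<11n$. It suffices to prove
$$|W(t,x)|\le e^{Cn}\sigma+2e^{-3n}\|w(s)\|,\qquad0\le x\le1. \tag{12}$$

On $[s,t]\times\omega'$ we have $|W_x|\le\sigma$ and $W(s,\bar x)=0$. Compare $\pm W$, using their Neumann data, with the supersolution
$$\sigma\big(\rho+(x-\bar x)^2/\rho+2\Lambda(t'-s)/\rho\big).$$
This gives $|W|\le C\sigma$ on that rectangle.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,\bar x]$ and to $0$ on $[\bar x+\rho,\infty)$. Then $|(\partial_t-a\partial_x^2)(\chi W)|\le C\sigma$. Put $R=1+44n\sqrt\theta$. Let $\widetilde W$ solve $\widetilde W_t=a\widetilde W_{xx}$ on $[s,t]\times[0,R]$, with the same initial and boundary values as $\chi W$. The maximum principle gives
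$$|\widetilde W-\chi W|\le C\sigma. \tag{13}$$
Moreover $Z(\widetilde W(s))<11n$.

Let $\epsilon=e^{-6n}$. By Cauchy–Schwarz, the oscillation of $W(t',\cdot)$ on $[0,\epsilon]$ is at most $e^{-3n}\|w(s)\|$. So that of $\widetilde W(t',\cdot)$ is at most
$$\beta=e^{-3n}\|w(s)\|+C\sigma.$$

Let $x_*\in[\epsilon,\bar x]$, and suppose that $0<M<|\widetilde W(t,x_*)|-\beta$. Lemma 4(1) gives a path from $(t,x_*)$ to the bottom along which $|\widetilde W|>M+\beta$. Replace $x$ by $\max(x,\epsilon)$ along this path. The new path lies in $[s,t]\times[\epsilon,R]$, and $|\widetilde W|>M$ on it.

Apply Proposition 7 on that rectangle, with $L=a\partial_x^2$, the profile $a_0^\nu$, $11n$ in place of $n$, and
$$x_j=R-2j\sqrt\theta\ge1,\qquad0\le j\le22n.$$
The spacing condition holds because $r=\psi_\theta'=\sqrt\theta$ on $[1,R]$. The time condition holds because $J\le7n+44n=51n$, by (10). By (13), $|\widetilde W(t,x_j)|\le C\sigma$. Hence $M\le e^{Cn}\sigma$. With (13) and the oscillation bound on $[0,\epsilon]$, this proves (12) on $[0,\bar x]$.

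For $[\bar x,1]$, reflect by $x\mapsto1-x$ and repeat the argument with two changes. First, the coefficient is now bounded below on the support of the cutoff. We modify it outside that support to be smooth and uniformly parabolic, and use the profile $1$. Second, $\widetilde W$ is given the Neumann condition at $0$, which $W$ now satisfies. Both (13) and Lemma 4(1) remain valid. ∎

### 5.5. One step of decay

We claim that, for all large $n$, there is $\tau_n\le Cn\theta_n$ such that every solution satisfies
$$\|u(\tau_n)\|\le e^{C_1n}\sup_{[0,\tau_n]\times\omega'}|u|+e^{-n}\|u(0)\|. \tag{14}$$

Let $K$ be a constant to be fixed below, and put
$$t_1=8\Lambda Kn\theta,\qquad t_2=t_1+\theta+51n\theta,\qquad\tau_n=t_2+8\Lambda n\theta.$$
By (11), Lemma 5 applies with $m=5n$ and $\lambda=(4\Lambda\theta)^{-1}$. It gives $u=w+z$ with
$$Z(w(0))<10n,\qquad\|w(0)\|\le\|u(0)\|,\qquad\|z(t_1)\|\le e^{-Kn}\|u(0)\|.$$

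Let $\sigma=\sup_{[t_1+\theta,\tau_n]\times\omega'}|w|$ and $H=e^{Cn}\sigma+4e^{-3n}\|u(0)\|$. Lemma 8 and (11) give, on $[t_2,\tau_n]$,
$$\frac d{dt}\|w\|^2=-2\int aw_x^2\le-\frac1{2\Lambda\theta}\big(\|w\|^2-5ne^nH^2\big).$$
Since $5n\le e^n$ for large $n$, integration yields
$$\|w(\tau_n)\|\le e^{-2n}\|u(0)\|+e^nH\le e^{C_1n}\sigma+5e^{-2n}\|u(0)\|,$$
where $C_1$ is independent of $K$.

Apply (S) to $z$ at scale $\sqrt\theta$. Since $\theta\ge n^{-2}$,
$$\sigma\le\sup_{[0,\tau_n]\times\omega'}|u|+C\sqrt n\,e^{-Kn}\|u(0)\|.$$
Take $K=C_1+2$. The total coefficient of $\|u(0)\|$ in the resulting bound for $\|u(\tau_n)\|$ is at most $(6+C\sqrt n)e^{-2n}$. This proves (14) for large $n$.

### 5.6. Summation

Let $B=C_1+1$, take $n_0\ge2B$ large, and define $n_{k+1}=\lfloor(1+1/B)n_k\rfloor$. Then $n_{k+1}-n_k\ge n_{k+1}/(4B)$. By (9),
$$\sum_kn_k\theta_{n_k}\le n_0\theta_{n_0}+4B\sum_{n>n_0}\theta_n\longrightarrow0\qquad\text{as }n_0\to\infty.$$
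Fix $n_0$ so large that $\sum_k\tau_{n_k}\le T/2$.

Put $T_0=T$, $T_{k+1}=T_k-\tau_{n_k}$ and $\Sigma=\sup_{[T/2,T]\times\omega'}|u|$. Apply (14) with initial time $T_{k+1}$. Since $(B+1)n_k\ge Bn_{k+1}$,
$$e^{-Bn_k}\|u(T_k)\|\le e^{-n_k}\Sigma+e^{-Bn_{k+1}}\|u(T_{k+1})\|.$$
Summing gives $\|u(T)\|\le e^{Bn_0}\Sigma$. Finally, (S) gives $\Sigma\le C_T\|u\|_{L^1((0,T)\times\omega)}$. All constants are independent of $\nu$, so (7) follows. ∎

## References

- [ACF] F. Alabau-Boussouira, P. Cannarsa, G. Fragnelli, Carleman estimates for degenerate parabolic operators with applications to null controllability, *J. Evol. Equ.* 6 (2006).
- [AE] G. Alessandrini, L. Escauriaza, Null-controllability of one-dimensional parabolic equations, *ESAIM COCV* 14 (2008).
- [ApE] J. Apraiz, L. Escauriaza, Null-control and measurable sets, *ESAIM COCV* 19 (2013).
- [AEWZ] J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, Observability inequalities and measurable sets, *J. Eur. Math. Soc.* 16 (2014).
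- [Ar] D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
- [BT] J. A. Bárcena-Petisco, M. Tucsnak, On the homogenization of norm and time optimal controls for parabolic equations with oscillating coefficients, arXiv:2609.14622.
- [B] M. Beceanu, Local exact controllability of the diffusion equation in one dimension, *Abstr. Appl. Anal.* (2003).
- [CMV] P. Cannarsa, P. Martinez, J. Vancostenoble, Carleman estimates for a class of degenerate parabolic operators, *SIAM J. Control Optim.* 47 (2008).
- [DP] D. Del Santo, M. Prizzi, Backward uniqueness for parabolic operators whose coefficients are non-Lipschitz continuous in time, *J. Math. Pures Appl.* 84 (2005).
- [FZ] E. Fernández-Cara, E. Zuazua, On the null controllability of the one-dimensional heat equation with BV coefficients, *Comput. Appl. Math.* 21 (2002).
- [FM] G. Fragnelli, D. Mugnai, Carleman estimates and observability inequalities for parabolic equations with interior degeneracy, *Adv. Nonlinear Anal.* 2 (2013).
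- [FI] A. Fursikov, O. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.
- [GK] F. Gantmacher, M. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.
- [IY] O. Imanuvilov, M. Yamamoto, Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations, *Publ. RIMS* 39 (2003).
- [KM] S. Karlin, J. McGregor, Coincidence probabilities, *Pacific J. Math.* 9 (1959).
- [KLZ] M. Kumar, X. Liu, X. Zhang, Quantitative linear approximation for controllability of quasi-linear parabolic equations, arXiv:2609.04969.
- [LR] G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. PDE* 20 (1995).
- [LeR] J. Le Rousseau, Carleman estimates and controllability results for the one-dimensional heat equation with BV coefficients, *J. Differential Equations* 233 (2007).
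- [Li] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.
- [LM] J.-L. Lions, B. Malgrange, Sur l'unicité rétrograde dans les problèmes mixtes paraboliques, *Math. Scand.* 8 (1960).
- [MRR] P. Martin, L. Rosier, P. Rouchon, Null controllability of one-dimensional parabolic equations by the flatness approach, *SIAM J. Control Optim.* 54 (2016).
- [Ma] H. Matano, Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation, *J. Fac. Sci. Univ. Tokyo* 29 (1982).
- [Mi] K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients, *Arch. Rational Mech. Anal.* 54 (1974).
- [PW] K. D. Phung, G. Wang, An observability estimate for parabolic equations from a measurable set in time and its applications, *J. Eur. Math. Soc.* 15 (2013).
- [T] R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, Springer, 1988.
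- [Z] X. Zhu, Observability from measurable sets for one-dimensional heat equations with bounded spacetime potentials, arXiv:2610.05704.
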